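\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\height}{h}
\DeclareMathOperator{\q}{q}
\DeclareMathOperator{\house}{house}
\DeclareMathOperator{\capa}{cap}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathbb K}}
\renewcommand{\L}{{\mathbb L}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\gerp}{\mathfrak{p}}
\newcommand{\ab}{{\mathrm{ab}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

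\title{The relative Lehmer problem in quadratic mean}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\alpha$ be a non-zero algebraic integer, not a root of unity, of degree~$d$ over the maximal abelian extension of a number field~$\K$. We show that the quadratic mean of $\log^+|\cdot|$ over the conjugates of~$\alpha$ is at least $c(\K)/d$, which is the optimal order. For $\K=\Q$ one may take $c=1/14$.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

Let $\alpha$ be a non-zero algebraic integer with conjugates $\alpha_1,\ldots,\alpha_D\in\C$ over~$\Q$. Write $\log^+x=\log\max\{1,x\}$, and set
$$
\height(\alpha):=\frac1D\sum_{j=1}^D\log^+|\alpha_j|,\qquad
\q(\alpha):=\Bigl(\frac1D\sum_{j=1}^D\bigl(\log^+|\alpha_j|\bigr)^2\Bigr)^{1/2},
$$
and $\house(\alpha):=\max_j|\alpha_j|$. Thus $\height(\alpha)$ is the Weil height, and
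$$
\height(\alpha)\le\q(\alpha)\le\log\house(\alpha).
$$
By Kronecker's theorem, all three quantities are positive unless $\alpha$ is a root of unity. We call $\alpha$ \textit{non-torsion} if it is neither~$0$ nor a root of unity.

\subsection{Lower bounds of Lehmer type}

Lehmer's problem~\cite{Le33} asks whether $\height(\alpha)\ge c/D$ for non-torsion~$\alpha$, with an absolute constant $c>0$. Dobrowolski~\cite{Do79} proved this up to a factor $(\log\log D/\log D)^3$.

It is expected that the abelian part of the degree is irrelevant. Fix a number field~$\K$, let $\K^\ab$ be its maximal abelian extension, and put
$$
d:=[\K^\ab(\alpha):\K^\ab].
$$
Amoroso and Dvornicich~\cite{AD00} proved that $\height(\alpha)\ge(\log5)/12$ when $\K=\Q$ and $d=1$. Amoroso and Zannier~\cite{AZ00} then showed that, in general,
\begin{equation}
\label{eaz}
\height(\alpha)\ge\frac{c(\K)}{d}\left(\frac{\log\log5d}{\log2d}\right)^{13}.
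\end{equation}
The logarithmic factor was improved by Amoroso and Delsinne~\cite{AD07}. The \textit{relative Lehmer problem} is to remove it.

For the house and the absolute degree, no logarithmic factor is needed. This is the conjecture of Schinzel and Zassenhaus~\cite{SZ65}, proved by Dimitrov~\cite{Di19} in the form $\log\house(\alpha)\ge(\log2)/(4D)$. Fili and Miner~\cite{FM13} proposed a scale of $L^r$ Lehmer conjectures, again with the absolute degree, which runs from Lehmer's problem ($r=1$) to that of Schinzel and Zassenhaus ($r=\infty$). We consider the relative problem at the exponent~$2$.

\begin{question}
\label{qumain}
Does every non-torsion algebraic integer satisfy $\q(\alpha)\ge c(\K)/d$?
\end{question}

The known bounds for the height give this only up to a power of $\log d$. A bound for the house does not give it either, since a single conjugate contributes very little to the mean.

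\subsection{Results}

The answer to Question~\ref{qumain} is ``yes''.

\begin{theorem}
\label{thmain}
Let $\K$ be a number field. There exists $c(\K)>0$ such that every non-torsion algebraic integer~$\alpha$ satisfies
$$
\q(\alpha)\ge\frac{c(\K)}{[\K^\ab(\alpha):\K^\ab]}.
$$
If $s=[\K:\Q]$ and $p>s$ is an odd prime which splits completely in~$\K$, then one may take $c(\K)^{-1}=3\,p^{sp+1}\,(p^s)!$.
\end{theorem}

This is proved in Section~\ref{sgen}. For $\K=\Q$ a shorter argument, given in Section~\ref{scyc}, yields a much better constant.

\begin{theorem}
\label{thcyc}
In Theorem~\ref{thmain} one may take $c(\Q)=1/14$.
\end{theorem}

The dependence on the degree cannot be improved.

\begin{example}
For $\alpha=2^{1/n}$ we have $\q(\alpha)=(\log2)/n$ and $d\le n$. Hence $d\q(\alpha)\le\log2$, while $d\to\infty$ with~$n$ by Theorem~\ref{thmain}.
\end{example}

We do not solve the relative Lehmer problem for the height itself. However, the trivial inequality $\q(\alpha)^2\le\height(\alpha)\log\house(\alpha)$ solves it when the house is of the smallest possible order.

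\begin{corollary}
Let $\alpha$ be a non-torsion algebraic integer of degree~$d$ over~$\K^\ab$. If $\house(\alpha)\le e^{M/d}$, then $\height(\alpha)\ge c(\K)^2/(Md)$.
\end{corollary}

Applying Theorem~\ref{thcyc} to a unit and to its inverse, we bound the Euclidean minimum of a unit lattice in terms of the largest abelian subfield.

\begin{corollary}
Let $u$ be a non-torsion unit of a number field~$\L$. Then
$$
\Bigl(\sum_{\sigma:\L\hookrightarrow\C}\bigl(\log|\sigma u|\bigr)^2\Bigr)^{1/2}\ge\frac{[\L:\Q]^{1/2}}{10\,[\L:\L\cap\Q^\ab]}.
$$
\end{corollary}

The general scheme of the proof is Dimitrov's~\cite{Di19}. A congruence produces an irrational power series with integral coefficients, and P\'olya's inequality~\cite{Po28} prevents this series from being holomorphic outside a set of capacity less than~$1$. Roots of order $p>2$ were used in this scheme by Habegger and Schmidt~\cite{HS24}.

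We need two further ingredients. The first replaces Dubinin's theorem~\cite{Du84}, used in~\cite{Di19}, by a capacity estimate which charges each singularity only the square of its logarithmic distance from the unit disk (Section~\ref{scap}). The second is a construction of a polynomial satisfying the required congruence at all primes of~$\K$ above~$p$ at once (Subsection~\ref{ssglue}). At a single prime, we use the alternative between Frobenius and inertia, together with twisting by roots of unity, as in~\cite{AD00,AZ00}.

\section{Preliminaries}

\subsection{Fields and polynomials}

We denote by $\mu$ the group of all roots of unity, by $\mu_{p^\infty}$ its $p$-primary part, and by $\zeta_m$ a primitive root of unity of order~$m$. The mean defining $\q(\alpha)$ may be taken over the complex embeddings of any number field containing~$\alpha$. Hence conjugate numbers have the same value of~$\q$, and
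$$
\q(\xi\alpha^k)=k\q(\alpha)\qquad(\xi\in\mu,\quad k\ge1).
$$

For a monic polynomial $A=\prod_j(X-a_j)$, a root of unity~$\xi$ and a positive integer~$k$, we put
$$
\xi*A:=\prod_j(X-\xi a_j),\qquad A_k:=\prod_j(X-a_j^k).
$$
We call $\xi*A$ a \textit{twist} of~$A$. The coefficients of $A_k$ are polynomials over~$\Z$ in those of~$A$. Field automorphisms act on polynomials through their coefficients, so that $\sigma(\xi*A)=\sigma\xi*\sigma A$. The following lemma is classical.

\begin{lemma}
\label{lcong}
Let $p$ be a prime and $R\subset\overline\Q$ a ring containing~$\zeta_p$. Let $A,B\in R[X]$ be monic of the same degree.
\begin{enumerate}
\item
\label{ifrob}
Modulo $pR$, the coefficients of $A_p$ are the $p$-th powers of those of~$A$.
\item
\label{ilift}
If $A\equiv B\pmod{pR}$, then $A_p\equiv B_p\pmod{p^2R}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $e$ is an elementary symmetric polynomial, then $e(x_1^p,x_2^p,\ldots)-e(x_1,x_2,\ldots)^p$ is $p$ times a symmetric polynomial over~$\Z$. This proves item~\ref{ifrob}.

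For item~\ref{ilift}, note that $A_p(X^p)=\pm\prod_{\zeta^p=1}A(\zeta X)$, with a sign depending only on~$p$ and the degree. Write $B=A+pC$ and $E(X):=C(X)\prod_{\zeta\ne1}A(\zeta X)$. Then
$$
\prod_{\zeta^p=1}B(\zeta X)\equiv\prod_{\zeta^p=1}A(\zeta X)+p\sum_{\zeta^p=1}E(\zeta X)\pmod{p^2R},
$$
and the last sum is divisible by~$p$.
\end{proof}

\subsection{A reduction}
\label{ssred}

Put $\A:=\K^\ab$, so that $\mu\subset\A$. In proving Theorems~\ref{thmain} and~\ref{thcyc} we may assume that
\begin{equation}
\label{estable}
\A(\alpha^k)=\A(\alpha)\qquad(k=1,2,\ldots).
\end{equation}
Indeed, suppose that $e:=[\A(\alpha):\A(\alpha^k)]>1$. The norm of~$\alpha$ in this extension is $\alpha^e$ times a root of unity. Hence $\alpha^e\in\A(\alpha^k)$, and the degree~$d'$ of~$\alpha^e$ over~$\A$ is at most $d/e$. Then $d\q(\alpha)\ge d'\q(\alpha^e)$, and we conclude by induction on~$d$.

We denote by~$P$ the minimal polynomial of~$\alpha$ over~$\A$. By~\eqref{estable}, all the polynomials~$P_k$, and all their twists, are irreducible of degree~$d$ over~$\A$.

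\section{A capacity estimate}
\label{scap}

By a \textit{star} we mean a set
$$
E_b:=\{0\}\cup\{e^{t+i\theta}:t\le b(\theta)\},
$$
where $b:\R/2\pi\Z\to\R$ is continuous and piecewise linear. Its complement in the Riemann sphere is simply connected. Hence there is a conformal bijection
\begin{equation}
\label{epsi}
\psi:\{|w|>1\}\to\C\smallsetminus E_b,\qquad\psi(w)=cw+O(1)\quad(w\to\infty),
\end{equation}
with $c>0$. The number~$c$ is the logarithmic capacity $\capa E_b$.

\begin{proposition}
\label{prcap}
Any $n\ge1$ complex numbers $z_1,\ldots,z_n$ belong to a star~$E$ with
$$
\log\capa E\le\frac{2\sqrt3}{\pi}\left(\sum_{k=1}^n\bigl(\log^+|z_k|\bigr)^2-\frac{\pi^2}{48n}\right).
$$
\end{proposition}

We use the following lemma, proved by the classical length--area method. We write $b^\pm=\max\{\pm b,0\}$.

\begin{lemma}
\label{lstar}
Assume that all slopes of~$b$ are equal to $\pm1/\sqrt3$. Then
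$$
\log\capa E_b\le I:=\frac1{2\pi}\int_0^{2\pi}\Bigl(3b^+(\theta)-\frac13b^-(\theta)\Bigr)d\theta.
$$
\end{lemma}

\begin{proof}
Write $z=e^{t+i\theta}$ and $b=b(\theta)$. For $t\ge b$ define
$$
u:=
\begin{cases}
\frac32(t-b),&\text{if $b>0$ and $t\le3b$},\\
\frac12(t-b),&\text{if $b<0$ and $t\le|b|$},\\
t,&\text{otherwise}.
\end{cases}
$$
This function is Lipschitz in $(t,\theta)$ and vanishes on the boundary of~$E_b$. In the three regions, $u_t^2+u_\theta^2$ is almost everywhere equal to $3$, $1/3$ and~$1$, respectively. The first two regions have thickness $2|b|$. Hence, for large~$T$,
\begin{equation}
\label{eenergy}
\frac1{2\pi}\int_0^{2\pi}\int_{b(\theta)}^T(u_t^2+u_\theta^2)\,dt\,d\theta=T+I.
\end{equation}

Let $\psi$ and~$c$ be as in~\eqref{epsi}, and put $U:=u\circ\psi$. On the image of the circle $|w|=\rho$ we have $t=\log(c\rho)+O(1/\rho)$. The Dirichlet integral is conformally invariant, so~\eqref{eenergy} gives
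$$
J(\rho):=\frac1{2\pi}\iint_{1<|w|<\rho}|\nabla U|^2=\log\rho+\log c+I+o(1)\qquad(\rho\to\infty).
$$
On the other hand, $U(w)\to0$ as $|w|\to1$. By the Cauchy--Schwarz inequality, for almost every~$\varphi$ we have
$$
U(\rho e^{i\varphi})^2\le\log\rho\int_1^\rho|\nabla U(re^{i\varphi})|^2\,r\,dr.
$$
Integrating in~$\varphi$, we obtain
$$
J(\rho)\ge\frac{\bigl(\log(c\rho)+O(1/\rho)\bigr)^2}{\log\rho}=\log\rho+2\log c+o(1).
$$
Comparing the two estimates, we find $\log c\le I$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prcap}]
Put $\lambda_k:=\log^+|z_k|$ and $S:=\sum_k\lambda_k^2$. Let $\theta_k$ be an argument of~$z_k$, chosen arbitrarily if $z_k=0$. Denoting by $\|\cdot\|$ the distance to $2\pi\Z$, define
$$
b(\theta):=\max_k\Bigl(\lambda_k-\frac{\|\theta-\theta_k\|}{\sqrt3}\Bigr).
$$
Since $b(\theta_k)\ge\lambda_k$, the star~$E_b$ contains all the~$z_k$. The region under the graph of~$b^+$ is covered by triangles of height~$\lambda_k$ and base $2\sqrt3\lambda_k$, so
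\begin{equation}
\label{eplus}
\int_0^{2\pi}b^+\le\sqrt3\,S.
\end{equation}

The set $\{b\ge0\}$ is the union of the $n$ closed arcs $\|\theta-\theta_k\|\le\sqrt3\lambda_k$, some of which may be points. Its complement consists of at most~$n$ open arcs. Let $w_j$ be their lengths, and put $W:=\sum_jw_j$. On these arcs, $\sqrt3\,b^-$ is the distance to $\{b\ge0\}$. Therefore
$$
\int_0^{2\pi}b^-=\sum_j\frac{w_j^2}{4\sqrt3}\ge\frac{W^2}{4\sqrt3\,n}.
$$
Further, $2\pi\le W+2\sqrt3\sum_k\lambda_k\le W+\sqrt{12nS}$. Using $(x+y)^2\le\frac43x^2+4y^2$, we deduce that $W^2\ge3\pi^2-36nS$. Hence
\begin{equation}
\label{eminus}
\frac13\int_0^{2\pi}b^-\ge\frac{\pi^2}{4\sqrt3\,n}-\sqrt3\,S.
\end{equation}
By~\eqref{eplus} and~\eqref{eminus} we have $2\pi I\le4\sqrt3\,\bigl(S-\pi^2/(48n)\bigr)$, and it remains to apply Lemma~\ref{lstar}.
\end{proof}

\section{Polynomials congruent to a $p$-th power}

In this section we turn Proposition~\ref{prcap} into an arithmetic statement.

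\begin{proposition}
\label{prkey}
Let $p$ be a prime. Let $\Phi$ be a monic polynomial with algebraic integer coefficients, which is not a $p$-th power in $\overline\Q[X]$, and let $\beta_1,\ldots,\beta_n$ be its distinct roots. Assume that for every place~$v$ of~$\overline\Q$ above~$p$ there is a monic polynomial~$\Psi$ with algebraic integer coefficients such that $(\Phi-\Psi^p)/p^2$ has $v$-integral coefficients. Then
$$
\sum_{k=1}^n\q(\beta_k)^2\ge\frac{\pi^2}{48n}.
$$
\end{proposition}

\subsection{Hankel determinants}

For a series $f=\sum_{j\ge0}f_jX^{-j}$, put $H_N(f):=\det(f_{j+k+1})_{0\le j,k<N}$. Kronecker's criterion (see \cite[Chapter~I]{Sa63}) states that $f$ is a rational function if $H_N(f)=0$ for all large~$N$. The next lemma is due to P\'olya~\cite{Po28}. We recall the proof in the case that we need.

\begin{lemma}
\label{lpolya}
Assume that $f\in\C[[X^{-1}]]$ converges near~$\infty$ and extends holomorphically to the complement of a star~$E$. Then
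$$
\limsup_{N\to\infty}|H_N(f)|^{1/N^2}\le\capa E.
$$
\end{lemma}

\begin{proof}
Let $\psi$ and~$c$ be as in~\eqref{epsi}. For $r>1$, let $\Gamma_r$ be the image under~$\psi$ of the circle $|w|=r$. Let $F_j$ be the polynomial part of the expansion of $(c\psi^{-1}(z))^j$ at~$\infty$. It is monic of degree~$j$. For $z\in\Gamma_r$ we have
$$
F_j(z)=\frac1{2\pi i}\int_{\Gamma_{r^2}}\frac{(c\psi^{-1}(y))^j}{y-z}\,dy=O\bigl((cr^2)^j\bigr),
$$
uniformly in $j$ and~$z$. Operations on rows and columns show that
$$
H_N(f)=\det\Bigl(\frac1{2\pi i}\int_{\Gamma_r}F_jF_kf\,dz\Bigr)_{0\le j,k<N}.
$$
Hence $|H_N(f)|\le N!\,C^N(cr^2)^{N(N-1)}$, with $C$ independent of~$N$. Now let $N\to\infty$, and then $r\to1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prkey}}

The hypothesis implies that $\deg\Phi=pm$, where $m$ is the degree of each of the polynomials~$\Psi$. Let $\L$ be a number field containing the~$\beta_k$, and consider
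$$
f:=\bigl(X^{-pm}\Phi(X)\bigr)^{1/p}\in1+X^{-1}\L[[X^{-1}]].
$$
This series is not a rational function, because $\Phi$ is not a $p$-th power.

We claim that its coefficients are algebraic integers. They are integral away from~$p$, since $\binom{1/p}{k}\in\Z[1/p]$. For $v\mid p$, write
$$
f=X^{-m}\Psi\cdot(1+p^2g)^{1/p},\qquad g:=\frac{\Phi-\Psi^p}{p^2\Psi^p}.
$$
Here $g$ is a series in~$X^{-1}$ with $v$-integral coefficients and no constant term. The $p$-adic order of $p^{2k}\binom{1/p}{k}$ is $k-\nu_p(k!)\ge0$. This proves the claim.

Let $\sigma:\L\hookrightarrow\C$ be an embedding, and let $E_\sigma$ be the star given by Proposition~\ref{prcap} for the points $\sigma\beta_1,\ldots,\sigma\beta_n$. The function $z^{-pm}(\sigma\Phi)(z)$ has neither zeros nor poles on the complement of~$E_\sigma$ in the sphere. Since this complement is simply connected, $\sigma f$ extends holomorphically to it. Moreover,
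$$
\frac1{[\L:\Q]}\sum_\sigma\log\capa E_\sigma\le\frac{2\sqrt3}\pi\Bigl(\sum_{k=1}^n\q(\beta_k)^2-\frac{\pi^2}{48n}\Bigr).
$$
Suppose that the right-hand side is negative. By Lemma~\ref{lpolya}, the norm of the algebraic integer $H_N(f)$ then tends to~$0$. Hence $H_N(f)=0$ for large~$N$, and $f$ is rational, a contradiction. \qed

\section{The cyclotomic case}
\label{scyc}

In this section we prove Theorem~\ref{thcyc}. We take $\A=\Q^\ab$ and assume~\eqref{estable}. Multiplying~$\alpha$ by a root of unity changes neither $\q(\alpha)$, nor~$d$, nor~\eqref{estable}. We may therefore assume that $P\in\Z[\zeta_m][X]$, and that no twist of~$P$ is defined over $\Q(\zeta_{m'})$ with $m'<m$. In particular, $m$ is odd or divisible by~$4$.

\begin{lemma}
\label{lpair}
There exist distinct monic polynomials $A,B\in\Z[\zeta_m][X]$, irreducible of degree~$d$ over~$\Q^\ab$, such that $A\equiv B\pmod4$. The roots of~$A$ are conjugate over~$\Q$ to~$\alpha^2$, and those of~$B$ to~$\alpha^2$ or~$\alpha^4$.
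\end{lemma}

\begin{proof}
Assume first that $m$ is odd, and let $\sigma$ be the automorphism $\zeta_m\mapsto\zeta_m^2$. Then $\sigma x\equiv x^2\pmod2$ on $\Z[\zeta_m]$. Lemma~\ref{lcong} gives first $\sigma P\equiv P_2\pmod2$, and then $\sigma P_2\equiv P_4\pmod4$. Take $A:=\sigma P_2$ and $B:=P_4$. They are distinct because $\q(\alpha^2)\ne\q(\alpha^4)$.

Now assume that $4\mid m$, and let $\tau:\zeta_m\mapsto-\zeta_m$ be the non-trivial automorphism of $\Q(\zeta_m)$ over $\Q(\zeta_{m/2})$. Then $\tau P\equiv P\pmod2$, whence $\tau P_2\equiv P_2\pmod4$. Take $A:=P_2$ and $B:=\tau P_2$. If $A=B$, then one of $\pm\alpha$ is a root of~$\tau P$, so that $\tau P=P$ or $\tau P=(-1)*P$. Thus $\tau$ fixes~$P$ or $\zeta_m*P$, which contradicts the minimality of~$m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thcyc}]
The polynomial $\Phi:=AB$ has $2d$ simple roots, and $\Phi\equiv A^2\pmod4$. Proposition~\ref{prkey} with $p=2$ gives
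$$
(4+16)\,d\q(\alpha)^2\ge\frac{\pi^2}{96d}.
$$
Hence $d\q(\alpha)\ge\pi/\sqrt{1920}>1/14$.
\end{proof}

\section{The general case}
\label{sgen}

In this section we prove Theorem~\ref{thmain}. We keep the notation of Subsection~\ref{ssred}, assume~\eqref{estable}, and put $G:=\Gal(\A/\K)$. Fix an odd prime $p>s=[\K:\Q]$ which splits completely in~$\K$. Such primes exist by Chebotarev's theorem. Let $\gerp_1,\ldots,\gerp_s$ be the primes of~$\K$ above~$p$, and let $\OO_i$ be the ring of elements of~$\A$ which are integral at all places above~$\gerp_i$. It is stable under~$G$.

There is a difficulty which does not occur over~$\Q$. Each~$\gerp_i$ supplies its own congruence, for its own twist of~$P$, whereas Proposition~\ref{prkey} requires a single polynomial that works for all the~$\gerp_i$.

\subsection{One prime at a time}

Fix~$i$, and an embedding $\A\hookrightarrow\overline{\Q_p}$ inducing~$\gerp_i$. Since $\K_{\gerp_i}=\Q_p$, the local Kronecker--Weber theorem \cite[Chapter~XIV, \S7]{Se79} shows that the image lies in $\Q_p(\mu)$. We obtain a continuous homomorphism
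$$
\Gal(\Q_p(\mu)/\Q_p)\to G.
$$
As $G$ is abelian, it depends only on~$\gerp_i$, and not on the embedding.

For $a\in\Z_p^\times$, let $\iota_i(a)\in G$ be the image of the automorphism which acts as $\zeta\mapsto\zeta^a$ on~$\mu_{p^\infty}$ and fixes the roots of unity of order prime to~$p$. Let $\phi_i\in G$ be the image of the automorphism which fixes~$\mu_{p^\infty}$ and raises the roots of unity of order prime to~$p$ to the power~$p$. For $n\ge1$ put $I_i(n):=\iota_i(1+p^n\Z_p)$.

Let $n_i\ge1$ be the smallest integer such that $I_i(n_i)$ fixes some twist of~$P$, and let $Q$ be such a twist. (It exists because the stabilizer of~$P$ in~$G$ is open.) When $n_i\ge2$, we set $\tau_i:=\iota_i(1+p^{n_i-1})$. Since $p$ is odd, $\tau_i$ generates $I_i(n_i-1)$ topologically. Also $\tau_i^p\in I_i(n_i)$.

\begin{lemma}
\label{llocal}
\begin{enumerate}
\item
If $n_i=1$, then $\phi_i^{-1}Q_{p^3}\equiv Q_{p^2}\pmod{p^2\OO_i}$.
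\item
If $n_i\ge2$, then $\tau_iQ_{p^2}\equiv Q_{p^2}\pmod{p^2\OO_i}$, and $\tau_iQ$ is not a twist of~$Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ be a coefficient of~$Q$. Under any embedding inducing~$\gerp_i$, it lies in the ring of integers $\Z_p[\eta][\zeta]$ of a field $\Q_p(\eta,\zeta)$, where $\eta$ is a root of unity of order prime to~$p$ and $\zeta$ has order~$p^{n_i}$. Write $x=\sum_ja_j\zeta^j$ with $a_j\in\Z_p[\eta]$. Then
$$
x^p\equiv y:=\sum_ja_j^p\zeta^{pj}\pmod p.
$$
If $n_i=1$, then $y\in\Z_p[\eta]$, and so $x^{p^2}\equiv y^p\equiv\phi_iy\equiv\phi_i(x^p)\pmod p$. If $n_i\ge2$, then $\tau_iy=y$, and so $\tau_i(x^p)\equiv x^p\pmod p$. By item~\ref{ifrob} of Lemma~\ref{lcong}, we obtain respectively
$$
\phi_i^{-1}Q_{p^2}\equiv Q_p\qquad\text{or}\qquad\tau_iQ_p\equiv Q_p\pmod{p\OO_i}.
$$
Item~\ref{ilift} of the same lemma now gives the stated congruences.

Finally, let $n_i\ge2$, and suppose that $\tau_iQ=\xi*Q$ with $\xi\in\mu$. Then
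$$
Q=\tau_i^pQ=\xi'*Q,\qquad\text{where}\quad\xi':=\xi\cdot\tau_i\xi\cdots\tau_i^{p-1}\xi.
$$
If $\xi'\ne1$, then some $Q_k$ has a multiple root, contrary to~\eqref{estable}. Hence $\xi'=1$. Since $\tau_i$ fixes the prime-to-$p$ part of~$\xi$, this part must be trivial, so $\xi\in\mu_{p^\infty}$. The map $\omega\mapsto\tau_i\omega/\omega=\omega^{p^{n_i-1}}$ is surjective on~$\mu_{p^\infty}$. Choose~$\omega$ with $\tau_i\omega/\omega=\xi^{-1}$. Then $\omega*Q$ is fixed by~$\tau_i$, hence by $I_i(n_i-1)$. This contradicts the minimality of~$n_i$.
\end{proof}

We restate this in a form which does not mention the twist~$Q$. Put
$$
\XX:=\{\xi*\sigma P_{p^k}:\ \xi\in\mu,\ \sigma\in G,\ k\ge2\}.
$$
For every $A\in\XX$, all the polynomials $A_k$ are irreducible of degree~$d$ over~$\A$. In particular, $\mu$ acts freely on~$\XX$. Let $\YY:=\XX/\mu$, and denote by $\overline A\in\YY$ the orbit of~$A$. The group~$G$ acts on~$\YY$, and commutes with the map $F:\overline A\mapsto\overline{A_p}$. We define commuting maps $t_1,\ldots,t_s:\YY\to\YY$ by
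$$
t_i:=
\begin{cases}
\phi_i^{-1}F,&\text{if $n_i=1$},\\
\tau_i,&\text{if $n_i\ge2$}.
\end{cases}
$$
For $A,A'\in\XX$ we write $A\sim_iA'$ if $A\equiv A'\pmod{p^2\OO_i}$. This relation is preserved by twisting, by~$G$ and by $A\mapsto A_p$. In particular, it induces an equivalence relation~$\sim_i$ on~$\YY$, two orbits being related if they have related representatives.

\begin{lemma}
\label{lline}
For every $y\in\YY$, the elements $y,t_iy,\ldots,t_i^{p-1}y$ are distinct, and belong to the same class for~$\sim_i$.
\end{lemma}

\begin{proof}
Write $y=\overline{\sigma Q_{p^k}}$, with $Q$ as in Lemma~\ref{llocal}. That lemma gives $t_iy\sim_iy$ when $\sigma=1$ and $k=2$. The general case follows by applying $\sigma F^{k-2}$.

If $n_i=1$, then $t_i$ multiplies by~$p$ the value of~$\q$ on the roots, so the listed elements are distinct. If $n_i\ge2$, then $t_i^py=y$, and it suffices to show that $t_iy\ne y$. Suppose that $t_iy=y$. Then $\tau_iQ_{p^k}$ is a twist of~$Q_{p^k}$, so some root of~$\tau_iQ$ is a root of~$Q$ multiplied by a root of unity. By irreducibility, $\tau_iQ$ is a twist of~$Q$, contrary to Lemma~\ref{llocal}.
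\end{proof}

\subsection{All primes at once}
\label{ssglue}

We need the following standard form of Cramer's rule. The ring is allowed to have zero divisors.

\begin{lemma}
\label{lcramer}
Let $M$ be a matrix over a non-zero commutative ring, with $m$ columns and fewer than~$m$ rows. Then there exist $r<m$ and a non-zero solution of $Mc=0$ with at most $r+1$ non-zero entries, each of which is, up to sign, a minor of~$M$ of order~$r$.
\end{lemma}

\begin{proof}
Take a non-zero minor of the largest possible order~$r$, the minor of order~$0$ being~$1$. Adjoin one more column to the corresponding submatrix. Let $c$ be the vector of signed maximal minors of the resulting $r\times(r+1)$ matrix, completed by zeros. Then $c\ne0$. Each entry of~$Mc$ is, up to sign, either a determinant with two equal rows or a minor of order $r+1$, and so it vanishes.
\end{proof}

\begin{proposition}
\label{prglue}
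There exist an integer~$N$ with $1\le N\le(p^s)!$, distinct polynomials $A^{(1)},\ldots,A^{(N)}\in\XX$, and exponents $e_1,\ldots,e_N\in\{1,\ldots,p-1\}$ with the following properties.
\begin{enumerate}
\item
\label{isize}
Every root~$\beta$ of every $A^{(j)}$ satisfies $\q(\beta)\le p^{sp+1}\q(\alpha)$.
\item
\label{isum}
For every~$i$ and every class for~$\sim_i$ in~$\XX$, the sum of the~$e_j$ with $A^{(j)}$ in this class is divisible by~$p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the set
$$
\BB:=\bigl\{t_1^{a_1}\cdots t_s^{a_s}\overline{P_{p^2}}:\ 0\le a_1,\ldots,a_s<p\bigr\}\subset\YY,
$$
and let $m\le p^s$ be its cardinality. For each $y\in\BB$ choose a representative $A^y\in\XX$. The roots~$\beta$ of its twists satisfy
$$
\q(\beta)\le p^{2+s(p-1)}\q(\alpha)\le p^{sp+1}\q(\alpha).
$$

Letting $a_i$ vary while the other exponents are fixed, we see from Lemma~\ref{lline} that every class for~$\sim_i$ in~$\BB$ has at least~$p$ elements. Hence there are at most $m/p$ such classes. For each~$i$ and each such class~$C$, choose $A^{i,C}\in\XX$ and roots of unity~$\xi_{i,y}$ such that
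\begin{equation}
\label{ereps}
A^y\sim_i\xi_{i,y}*A^{i,C}\qquad(y\in C).
\end{equation}

Let $R:=\F_p[\mu]$ be the group algebra, and write $[\xi]$ for its basis element corresponding to $\xi\in\mu$. Consider the linear system
\begin{equation}
\label{esystem}
\sum_{y\in C}[\xi_{i,y}]\,c_y=0\qquad\text{for all $i$ and~$C$}
\end{equation}
in the unknowns $c_y\in R$, $y\in\BB$. It has $m$ unknowns and at most $sm/p<m$ equations. Let $(c_y)$ be the solution given by Lemma~\ref{lcramer}. A minor of order~$r$ of this system is a signed sum of at most~$r!$ elements~$[\xi]$. Hence the~$c_y$ have at most $(r+1)!\le m!$ terms altogether.

The vector space $\F_p[\XX]$ with basis~$\XX$ is an $R$-module through twisting. The~$A^y$ are linearly independent over~$R$, since they lie in distinct free orbits of~$\mu$. Therefore
$$
e:=\sum_{y\in\BB}c_yA^y\in\F_p[\XX]
$$
is non-zero, and has at most $m!$ terms. Write $e=\sum_{j=1}^Ne_jA^{(j)}$, with distinct $A^{(j)}\in\XX$ and $1\le e_j<p$. Each $A^{(j)}$ is a twist of some~$A^y$, which proves item~\ref{isize}.

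The projection $\pi_i:\F_p[\XX]\to\F_p[\XX/{\sim_i}]$ is $R$-linear. By~\eqref{ereps} and~\eqref{esystem},
$$
\pi_i(e)=\sum_C\Bigl(\sum_{y\in C}[\xi_{i,y}]\,c_y\Bigr)\pi_i(A^{i,C})=0.
$$
This is item~\ref{isum}.
\end{proof}

\subsection{Proof of Theorem~\ref{thmain}}

With the notation of Proposition~\ref{prglue}, put
$$
\Phi:=\prod_{j=1}^N\bigl(A^{(j)}\bigr)^{e_j}.
$$
The $A^{(j)}$ are distinct monic irreducible polynomials of degree~$d$ over~$\A$. Hence $\Phi$ has $Nd$ distinct roots, and it is not a $p$-th power.

Fix~$i$, and group the factors into classes for~$\sim_i$. Modulo $p^2\OO_i$, all the factors in a class may be replaced by one of them. By item~\ref{isum}, this gives $\Phi\equiv\Psi_i^p\pmod{p^2\OO_i}$, where $\Psi_i$ is a product of some of the~$A^{(j)}$, possibly with repetitions. Every place of~$\overline\Q$ above~$p$ lies above one of the~$\gerp_i$, so Proposition~\ref{prkey} applies. Together with item~\ref{isize}, it gives
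$$
Nd\cdot p^{2(sp+1)}\q(\alpha)^2\ge\frac{\pi^2}{48Nd}.
$$
Since $N\le(p^s)!$ and $\pi/\sqrt{48}>1/3$, the theorem follows. \qed

\section{Concluding remarks}

The exponent~$2$ enters through~\eqref{eplus}, and it reflects the behavior of capacity: attaching the segment $[1,e^\lambda]$ to the closed unit disk raises its capacity to $\cosh^2(\lambda/2)=1+\lambda^2/4+O(\lambda^4)$. Our argument does not reach smaller exponents.

\begin{question}
Does Theorem~\ref{thmain} remain true for the mean of order~$r$, for some $r\in[1,2)$?
\end{question}

For $r=1$ this is the relative Lehmer problem for algebraic integers.

Our constant $c(\K)$ depends on a prime which splits completely in~$\K$. For $d=1$, Amoroso and Zannier~\cite{AZ10} obtained a lower bound for the height depending only on $[\K:\Q]$.

\begin{question}
Can $c(\K)$ in Theorem~\ref{thmain} be taken to depend only on $[\K:\Q]$?
\end{question}

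{\footnotesize
\begin{thebibliography}{99}

\bibitem{AD07}
F.~Amoroso and E.~Delsinne, \emph{Une minoration relative explicite pour la hauteur dans une extension d'une extension ab\'elienne}, Diophantine geometry, CRM Series~4, Ed. Norm., Pisa, 2007, 1--24.

\bibitem{AD00}
F.~Amoroso and R.~Dvornicich, \emph{A lower bound for the height in abelian extensions}, J. Number Theory \textbf{80} (2000), 260--272.

\bibitem{AZ00}
F.~Amoroso and U.~Zannier, \emph{A relative Dobrowolski lower bound over abelian extensions}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{29} (2000), 711--727.

\bibitem{AZ10}
F.~Amoroso and U.~Zannier, \emph{A uniform relative Dobrowolski's lower bound over abelian extensions}, Bull. Lond. Math. Soc. \textbf{42} (2010), 489--498.

\bibitem{Di19}
V.~Dimitrov, \emph{A proof of the Schinzel--Zassenhaus conjecture on polynomials}, arXiv:1912.12545 (2019).

\bibitem{Do79}
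E.~Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. \textbf{34} (1979), 391--401.

\bibitem{Du84}
V.~N. Dubinin, \emph{On the change in harmonic measure under symmetrization}, Mat. Sb. \textbf{124(166)} (1984), 272--279.

\bibitem{FM13}
P.~Fili and Z.~Miner, \emph{Orthogonal decomposition of the space of algebraic numbers and Lehmer's problem}, J. Number Theory \textbf{133} (2013), 3941--3981.

\bibitem{HS24}
P.~Habegger and H.~Schmidt, \emph{Lower bounds for the canonical height of a unicritical polynomial and capacity estimates}, Forum Math. Sigma \textbf{12} (2024).

\bibitem{Le33}
D.~H. Lehmer, \emph{Factorization of certain cyclotomic functions}, Ann. of Math. (2) \textbf{34} (1933), 461--479.

\bibitem{Po28}
G.~P\'olya, \emph{\"Uber gewisse notwendige Determinantenkriterien f\"ur die Fortsetzbarkeit einer Potenzreihe}, Math. Ann. \textbf{99} (1928), 687--706.

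\bibitem{Sa63}
R.~Salem, \emph{Algebraic numbers and Fourier analysis}, Heath, Boston, 1963.

\bibitem{SZ65}
A.~Schinzel and H.~Zassenhaus, \emph{A refinement of two theorems of Kronecker}, Michigan Math. J. \textbf{12} (1965), 81--85.

\bibitem{Se79}
J.-P. Serre, \emph{Local fields}, Graduate Texts in Mathematics~67, Springer, New York, 1979.

\end{thebibliography}
}

\end{document}
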